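\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amsfonts, amsthm, amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\u}{{\bf u}}
\renewcommand{\d}{{\bf d}}
\newcommand{\w}{{\bf w}}
\newcommand{\e}{{\bf e}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Dv}{{\rm div}\,}
\newcommand{\curl}{{\rm curl}\,}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\renewcommand{\O}{\Omega}
\newcommand{\D}{\Delta}
\newcommand{\f}{\frac}
\newcommand{\F}{{\mathtt F}}
\newcommand{\G}{{\mathtt G}}
\newcommand{\Ry}{{\mathsf R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cH}{{\mathcal H}}
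\newcommand{\cL}{{\mathcal L}}
\newcommand{\cF}{{\mathcal F}}

\title[Non-Uniqueness for the Flow of Liquid Crystals]
{Non-Uniqueness of Weak Solutions to the Three-Dimensional Flow of Liquid Crystals, with or without Inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Liquid crystal, weak solution, non-uniqueness, Stokes flow, self-similar solution}
\subjclass[2020]{35A02, 35Q35, 76A15, 76D07.}

\begin{document}

\begin{abstract}
Finite-energy weak solutions of the three-dimensional flow of nematic liquid crystals are shown to be non-unique for a dense set of initial data, in every smooth bounded domain and without external force. The cause is an instability of the director field, which is present at every Reynolds number, including zero. The fluid may start from rest, and the different velocities may have any prescribed finite number of continuous derivatives up to the initial time. For the Lin--Liu system the result holds for all values of the physical constants. For unit directors with values in a hemisphere it holds when the elastic constant is large.
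\end{abstract}
\maketitle

\section{Introduction}

A nematic liquid crystal is a fluid of elongated molecules which tend to point in a common direction. Distorting this direction costs elastic energy, and the resulting stress sets the fluid in motion. In ordinary nematics such motions are so slow that inertia is negligible, and the elastic force is balanced by viscosity and pressure. We refer to de Gennes--Prost \cite{Gen} for the physical background.

The simplified Ericksen--Leslie model of this flow (\cite{Lin,LL}) is
\begin{subequations}\label{e1}
\begin{align}
&\rho(\partial_t\u+\u\cdot\nabla\u)-\mu\D\u+\nabla P=-\lambda\Dv(\nabla\d\odot\nabla\d),\\
&\partial_t\d+\u\cdot\nabla\d=\gamma(\D\d-f(\d)),\\
&\Dv\u=0,
\end{align}
\end{subequations}
where $\u\in\R^3$ is the velocity, $\d\in\R^3$ the director, $P$ the pressure, and $\nabla\d\odot\nabla\d=(\nabla\d)^\top\nabla\d$. The constants $\mu,\lambda,\gamma$ are positive. We allow the constant density $\rho\ge0$ to vanish, in which case $\u$ solves the steady Stokes equations at each time. The Reynolds number of a flow on the time scale of director relaxation is
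$$\Ry=\rho\gamma/\mu .$$
We treat the three usual choices of $f$:
\begin{enumerate}
\item[(A)] $f(\d)=0$;
\item[(B)] $f(\d)=\varepsilon^{-2}(|\d|^2-1)\d$, the Ginzburg--Landau penalty, with $\varepsilon>0$ fixed;
\item[(C)] $f(\d)=-|\nabla\d|^2\d$, together with the constraint $|\d|=1$.
\end{enumerate}
The system is posed in a smooth bounded domain $\O\subset\R^3$ with
\begin{equation}\label{ibc}
(\u,\d)|_{t=0}=(\u_0,\d_0),\qquad (\u,\d)|_{\partial\O}=(0,\d_0).
\end{equation}
When $\rho=0$ the initial condition on $\u$ is dropped.

For $\rho>0$, global weak solutions in cases (A) and (B) go back to Lin--Liu \cite{LL}, who studied partial regularity in \cite{LL2}. In case (C) they were obtained by Lin--Wang \cite{LW} when $\d_0$ takes values in a hemisphere. Hu--Wang \cite{HW} constructed strong solutions in case (A), proved that a weak solution must agree with the strong one while the latter exists, and pointed out that the uniqueness of weak solutions was open. Well-posedness in case (C) for small data in $BMO^{-1}\times BMO$ is due to Wang \cite{W}.

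Two sources of non-uniqueness are now known, and each belongs to one equation of \eqref{e1} taken alone. For constant $\d$ the system reduces to the Navier--Stokes equations. Their Leray--Hopf solutions were shown to be non-unique with a force by Albritton--Bru\'e--Colombo \cite{ABC}, and without force in $\R^3$ by Hou--Wang--Yang \cite{HWY}, with computer assistance, and by Hou--Qin--Song--Zhang \cite{HQSZ}. These examples need inertia and a singular velocity. In case (C) the system also inherits the non-uniqueness of the harmonic map heat flow for maps with large image; see Coron \cite{Co}, Germain--Ghoul--Miura \cite{GGM} and Gong--Huang--Li \cite{GHL}. None of this decides the question for a slowly moving liquid crystal, that is, for $\rho=0$ or for regular velocities, when the director equation by itself is well posed.

In this paper we show that uniqueness fails there as well, because of the coupling between the two equations. In case (A) with $\rho=0$, for instance, each equation is linear and uniquely solvable for its own unknown, and yet the system has a continuum of solutions satisfying the energy equality. The initial director is explicit. Near one point it is the spiral
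$$\big(s\cos(\omega\log|x|),\ s\sin(\omega\log|x|),\ {\rm const}\big).$$

Our strategy is the following. A director which depends only on $|x|$ and $t$ exerts a pure pressure, so the spiral can relax with the fluid at rest. This relaxation is unstable. Where the turns of the spiral are pressed together, diffusion lowers their amplitude faster, so that they resist less and are compressed further. When $\lambda s^2/(\mu\gamma)$ is large, the flow keeps the elastic forces almost in balance. The linearized system then reduces to a scalar heat equation with a large positive potential, and this limit equation does not involve $\Ry$.

The passage from an unstable self-similar solution to non-uniqueness is the program of Jia--\v Sver\'ak \cite{JS}. The use of a large amplitude to reach a simpler spectral problem is taken from Vishik \cite{V} and \cite{ABC}, and the transfer to a bounded domain is in the spirit of \cite{ABC2}. What is new here is the unstable solution, which needs no force, and the analysis of its spectrum, which needs no computation.

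The paper is arranged as follows. The results are stated in Section 2. Section 3 contains linear estimates and the properties of the spiral. The linear instability is proved in Section 4. We construct the solutions in Section 5 and complete the proofs in Section 6.

\bigskip
\section{Main Results}

Let $W(\d)=(|\d|^2-1)^2/(4\varepsilon^2)$ in case (B) and $W=0$ otherwise, and set
$$E(t)=\int_\O\Big(\f\rho2|\u|^2+\f\lambda2|\nabla\d|^2+\lambda W(\d)\Big)dx .$$

\begin{Definition}
A \textit{weak solution} on $[0,T]$ is a pair with $\u\in L^2(0,T;H^1_0)$, $\sqrt\rho\,\u\in L^\infty(0,T;L^2)$ and $\d\in L^\infty(0,T;H^1)$, which satisfies \eqref{e1}--\eqref{ibc} in the sense of distributions and, for almost all $t$,
\begin{equation}\label{en}
E(t)+\int_0^t\!\!\int_\O\big(\mu|\nabla\u|^2+\lambda\gamma|\D\d-f(\d)|^2\big)dxdt'\le E(0).
\end{equation}
It is called \textit{regular} if it is smooth in $\overline\O\times(0,T]$, if $(\sqrt\rho\,\u,\d)\in C([0,T];L^2\times H^1)$, and if \eqref{en} is an equality for every $t$.
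\end{Definition}

We now describe the data. Let $B_r$ be the ball of radius $r$ about the origin, and suppose $B_{4r_0}\subset\O$. Let $\u_0\in H^1_0(\O)$ be divergence free, and let $\d_1\in C^\infty(\overline\O)$ be equal to $\e_3=(0,0,1)$ in $B_{4r_0}$. Let $\chi,\zeta\in C_c^\infty(B_{r_0})$ be radial, with $0\le\chi\le1$ and $\chi=1$ near the origin. For $s,\omega>0$ put
\begin{equation}\label{data}
\d_0=\d_1+\big(s\chi\cos(\omega\log|x|),\ s\chi\sin(\omega\log|x|),\ \zeta\big).
\end{equation}
Then $\d_0$ is bounded, is smooth away from the origin, and belongs to $W^{1,p}(\O)$ for all $p<3$.

\begin{Theorem}\label{T1}
For every integer $k\ge0$ there is $\omega_k$, and for all $\omega\ge\omega_k$ and $\Ry\ge0$ there is $a_0=a_0(\omega,\Ry)$, with the following property. Consider case {\rm(A)} or {\rm(B)} with the data \eqref{data}, and assume
$$\lambda s^2\ge a_0^2\,\mu\gamma .$$
Then,
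\begin{enumerate}
\item for some $T>0$, the problem \eqref{e1}--\eqref{ibc} has regular weak solutions $(\u^\tau,\d^\tau)$, $\tau\in[-1,1]$, on $[0,T]$, with $\u^\tau\ne\u^{\tau'}$ and $\d^\tau\ne\d^{\tau'}$ whenever $\tau\ne\tau'$;
\item if $\u_0=0$ and $\d_1\equiv\e_3$, these solutions can be chosen with $\u^\tau\in C^k(\overline\O\times[0,T])$ for all $\tau$.
\end{enumerate}
\end{Theorem}

Since $s$ is free, there is no restriction on $\rho,\mu,\lambda,\gamma$. Thus the theorem covers the normalization $\rho=\mu=\lambda=\gamma=1$ of \cite{HW}, as well as $\rho=0$. For unit directors the amplitude is limited, and we need $\lambda$ to be large.

\begin{Theorem}\label{T2}
Let $k,\omega,a_0$ be as in Theorem \ref{T1}. There is $\Lambda=\Lambda(k,\omega,\Ry,\O)>a_0^2$ such that, if $\lambda\ge\Lambda\mu\gamma$, both conclusions of Theorem \ref{T1} hold in case {\rm(C)} for all data \eqref{data} with
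$$|\d_1|=1,\qquad s=a_0\sqrt{\mu\gamma/\lambda},\qquad \zeta=\sqrt{1-s^2\chi^2}-1 .$$
If $\d_1$ takes values in the hemisphere $S^2_+=\{|\d|=1,\ d_3\ge0\}$, then so does every $\d^\tau$.
\end{Theorem}

The spiral can be inserted at an arbitrarily small cost in energy. Write $L^2_{\rm div}$ for the closure in $L^2(\O)$ of the divergence-free test fields.

\begin{Corollary}\label{C1}
In cases {\rm(A)} and {\rm(B)}, for all values of the constants, the data which admit a continuum of regular weak solutions are dense in $L^2_{\rm div}\times H^1(\O;\R^3)$. In case {\rm(C)} with $\lambda\ge\Lambda\mu\gamma$, they are dense in $L^2_{\rm div}\times H^1(\O;S^2_+)$.
\end{Corollary}

\begin{Remark}
For $\rho>0$ the solutions in Corollary \ref{C1} can be continued from time $T$ by the existence theorems of \cite{LL,LW}. Hence global weak solutions in the classes of those papers are not unique.
\end{Remark}

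\begin{Remark}
For the Navier--Stokes equations, a Leray--Hopf solution with bounded velocity is unique \cite{Se}. By part (2), no condition of finite order on the velocities implies uniqueness for \eqref{e1}, even if it is imposed on both solutions. So the weak-strong uniqueness theorem of \cite{HW} cannot be freed from all assumptions on the director beyond finite energy.
\end{Remark}

\begin{Remark}
Our data are singular at one point. We do not decide whether uniqueness can fail for smooth data, nor whether Theorem \ref{T2} holds for all $\lambda$.
\end{Remark}

\bigskip
\section{Preliminaries}

\subsection{Normalization}
Put $c=\sqrt{\mu\gamma/\lambda}$, $a=s/c$ and $\d=\e_3+c\psi$. With $\gamma t$ as the new time and $\u/\gamma$ as the new velocity, \eqref{e1} becomes
\begin{equation}\label{e2}
\begin{cases}
\Ry(\partial_t\u+\u\cdot\nabla\u)-\D\u+\nabla P=-\Dv(\nabla\psi\odot\nabla\psi),\qquad \Dv\u=0,\\
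\partial_t\psi+\u\cdot\nabla\psi-\D\psi=\cF(\psi).
\end{cases}
\end{equation}
In cases (A) and (B), $\cF$ is a polynomial with $\cF(0)=0$, and $a\ge a_0$. In case (C),
$$\cF(\psi)=c|\nabla\psi|^2(\e_3+c\psi),$$
$a=a_0$, and $c\le\Lambda^{-1/2}$ will be small. We identify $\R^2\times\{0\}$ with $\C$, so that the spiral is $a|x|^{i\omega}$.

\subsection{Linear estimates}
Let $O$ be $\O$ or $\R^3$. We denote by $\cH_Og$ the solution of $\partial_t\eta-\D\eta=g$, and by $\cV_OS$ the solution of
$$\Ry\partial_t\u-\D\u+\nabla P=-\Dv S,\qquad\Dv\u=0,$$
in $O$ with zero initial and boundary values. Both are extended by zero outside $O$. Let $m=4$ if $\Ry>0$ and $m=6$ if $\Ry=0$. For $\sigma\ge0$ and $0<T\le1$, define Banach spaces $X_\sigma$ and $Y_\sigma$ of functions on $\R^3\times(0,T]$ by the norms
\begin{align*}
\|\eta\|_{X_\sigma}&=\sup_{0<t\le T}t^{-\sigma}\big(\|\eta(t)\|_{L^\infty}+t^{\f18}\|\nabla\eta(t)\|_{L^4}\big),\\
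\|\u\|_{Y_\sigma}&=\sup_{0<t\le T}t^{\f12-\f3{2m}-\sigma}\|\u(t)\|_{L^m}.
\end{align*}

\begin{Lemma}\label{l1}
For $2\le n\le4$, with $C$ independent of $T$,
\begin{align*}
\|\cV_OS\|_{Y_\sigma}&\le C\sup_{0<t\le T} t^{\f14-\sigma}\|S(t)\|_{L^2(O)},\\
\|\cH_Og\|_{X_\sigma}&\le C\sup_{0<t\le T} t^{1-\f3{2n}-\sigma}\|g(t)\|_{L^n(O)}.
\end{align*}
\end{Lemma}

\begin{proof}
For $\Ry=0$ the first inequality follows from $\|\u\|_{L^6}\le C\|\nabla\u\|_{L^2}\le C\|S\|_{L^2}$. For $\Ry>0$, the Stokes semigroup composed with the projected divergence maps $L^2$ to $L^4$ with norm at most $Ct^{-7/8}$. The heat semigroup maps $L^n$ to $L^\infty$ with norm at most $Ct^{-\f3{2n}}$, and its gradient maps $L^n$ to $L^4$ with norm at most $Ct^{-\f18-\f3{2n}}$. All these singularities are integrable, and Duhamel's formula gives the result.
\end{proof}

We use the second inequality with $\f1n=\f1m+\f14$ for transport terms, with $n=2$ for products of two gradients, and with $n=4$ for bounded terms.

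\subsection{The spiral solution}
Let $\Phi=e^{t\D}|x|^{i\omega}$ and $\Psi=a\Phi$. For a function $\psi$ of $r=|x|$ and $t$, the field $\Dv(\nabla\psi\odot\nabla\psi)$ is radial and hence a gradient. Thus $(0,\Psi)$ solves \eqref{e2} in $\R^3$ with $\cF=0$.

By scaling, $\partial_r\Phi=r\,t^{\f{i\omega}2-1}\phi(y)$, where $y=r/\sqrt t$ and $\phi$ is smooth and even. Since $r^{-1}\partial_r\Phi$ solves the radial heat equation in five dimensions,
\begin{equation}\label{phi}
\phi''+G\phi'=\Big(\f{i\omega}2-1\Big)\phi,\qquad G(y)=\f4y+\f y2 .
\end{equation}
Taylor's formula in the heat convolution gives $\partial_r^j(\Phi(r,1)-r^{i\omega})=O(r^{-2-j})$ as $r\to\infty$. Hence
\begin{equation}\label{asy}
\phi=i\omega y^{i\omega-2}\big(1+O(y^{-2})\big),\qquad \phi'/\phi=O(y^{-1}),\qquad\text{as }y\to\infty .
\end{equation}
In particular $|\nabla\Psi|\le C(r+\sqrt t)^{-1}$ and $\|\nabla\Psi(t)\|_{L^4}\le Ct^{-1/8}$.

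\begin{Lemma}\label{l2}
The function $\phi$ has no zeros, so that $|\phi|$ is comparable to $(1+y^2)^{-1}$. Write $\phi'/\phi=p+iq$ with $p,q$ real. Then $|p|+|q|\le C_\omega\, y/(1+y^2)$, the derivatives $p',q'$ are bounded, and
\begin{equation}\label{pq}
p'\le q^2+1,\qquad \omega\le C\Big(1+\int_1^2q^2dy\Big),
\end{equation}
where $C$ is an absolute constant.
\end{Lemma}

\begin{proof}
A smooth solution of \eqref{phi} is determined by its value at $0$, so $\phi(0)\ne0$. Moreover
$$\big(y^4e^{y^2/4}\,\Im(\bar\phi\phi')\big)'=\f\omega2\,y^4e^{y^2/4}|\phi|^2 .$$
Thus $\Im(\bar\phi\phi')>0$ for $y>0$, and $\phi\neq0$. Equation \eqref{phi} now reads
\begin{equation}\label{ric}
p'+p^2-q^2+Gp=-1,\qquad q'+2pq+Gq=\f\omega2 .
\end{equation}
The bounds on $p,q,p',q'$ follow from $\phi'(0)=0$, \eqref{asy} and \eqref{ric}.

We claim that $Gp>-2$. This holds near $0$, where $Gp\to-4/5$. Note that $G^2\ge8$ and $G'\le1/2$. At a first zero of $p+2/G$ we would have
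$$\Big(p+\f2G\Big)'\ge1-\f4{G^2}-\f{2G'}{G^2}\ge\f38,$$
which is impossible. The claim and \eqref{ric} give $p'\le q^2+1$.

Finally, fix a nonzero real $\xi\in C_c^\infty(1,2)$, multiply both equations in \eqref{ric} by $\xi^2$, and integrate by parts. The first gives $\int\xi^2p^2\le2\int\xi^2q^2+C$. The second gives $\omega\le C(1+\int\xi^2p^2+\int_1^2q^2)$. This proves \eqref{pq}.
\end{proof}

\bigskip
\section{Linear Instability}

Let $\F=\nabla\Psi$, so that $\u\cdot\nabla\Psi=\F\u$, and write $\Sigma(\F,\G)=\F^\top\G+\G^\top\F$. The linearization of \eqref{e2} with $\cF=0$ at $(0,\Psi)$ is
\begin{equation}\label{lin}
\begin{cases}
\Ry\partial_t\u-\D\u+\nabla P=-\Dv\Sigma(\F,\nabla\eta),\qquad\Dv\u=0,\\
\partial_t\eta-\D\eta=-\F\u .
\end{cases}
\end{equation}
With zero initial data it takes the form $\eta=\cL\eta$, where
$$\cL\eta=-\cH_{\R^3}\big(\F\,\cV_{\R^3}\Sigma(\F,\nabla\eta)\big).$$
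By Lemma \ref{l1}, $\cL$ is bounded on each $X_\sigma$. The aim of this section is the following result.

\begin{Proposition}\label{P1}
For every $k\ge0$ there is $\omega_k$ such that, for $\omega\ge\omega_k$, $\Ry\ge0$ and $a\ge a_0(\omega,\Ry)$, there exists $\eta_*\in X_{2k+3}$ with $\eta_*=\cL\eta_*$ which does not vanish identically on any interval $(0,T]$.
\end{Proposition}

\subsection{Reduction to one space dimension}
Let $\varphi$ be the polar angle and $\e_r,\e_\varphi$ the corresponding unit vectors. In this subsection a prime denotes $\partial_r$. We seek
\begin{equation}\label{ans}
\u=v\cos\varphi\,\e_r-\Big(v+\f{rv'}2\Big)\sin\varphi\,\e_\varphi,\qquad
\eta=(\alpha+i\beta)\Psi'\cos\varphi,
\end{equation}
with real functions $v,\alpha,\beta$ of $(r,t)$. This $\u$ is divergence free. Write
$$r\Phi'=be^{i\vartheta},\qquad \ell=b'/b,\qquad q=\vartheta',\qquad h=b/r^2,$$
with $b>0$. At $t=1$ we have $b=y^2|\phi|$, $\ell=2/y+p$, $h=|\phi|$, and $q$ is the function in Lemma \ref{l2}. Let $\mathcal D=\partial_t-\partial_r^2-2\ell\partial_r$. The function $r\Phi'$ is annihilated by $\partial_t-\partial_r^2+2r^{-2}$. Separating modulus and argument, we find
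\begin{equation}\label{conj}
\mathcal Dq=2\ell'q,\qquad b\,\mathcal Dg=\Big(\partial_t-\partial_r^2+\f2{r^2}+q^2\Big)(bg)\quad\text{for any }g .
\end{equation}

Since $\Psi'\cos\varphi=\partial_{x_3}\Psi$ solves the heat equation, the equation for $\eta$ in \eqref{lin} is equivalent to
\begin{equation}\label{ab}
\mathcal D\alpha=-2q\beta'-v,\qquad \mathcal D\beta=2q\alpha'.
\end{equation}
Up to a gradient, the force in \eqref{lin} equals
$$-\Re\big(\D\eta\,\nabla\bar\Psi-\eta\,\nabla\D\bar\Psi\big)=-\f{a^2}{r^2}(b^2z)'\cos\varphi\,\e_r,\qquad z:=\alpha'-2q\beta .$$
Its curl is $-a^2r^{-4}(b^2z)'\,\e_3\times x$. With $\D_5=r^{-4}\partial_r(r^4\partial_r)$ we have
$$\curl\u=-\tfrac12(\D_5v)\,\e_3\times x,\qquad \D(g(r)\,\e_3\times x)=(\D_5g)\,\e_3\times x.$$
Therefore the curl of the momentum equation holds for $r>0$ provided that
\begin{equation}\label{veq}
\big(\Ry\partial_tv-\D_5v\big)'=2a^2r^{-4}b^2z .
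\end{equation}

Differentiating the first equation of \eqref{ab}, and using the second one with \eqref{conj}, we get
$$\mathcal D\alpha'=2\ell'\alpha'-2(q\beta')'-v',\qquad
\mathcal D(q\beta)=2\ell'q\beta+2q^2\alpha'-2q'\beta'.$$
Hence
\begin{equation}\label{zeq}
\mathcal Dz=(2\ell'-4q^2)z-v'+2q'\beta'-2q\beta''-8q^3\beta .
\end{equation}
Now introduce
\begin{equation}\label{NMQ}
N=b\beta,\qquad M=bz,\qquad Q=\f{r^2v'}{\sqrt2\,a}.
\end{equation}
By \eqref{conj}, the second equation of \eqref{ab} and the equations \eqref{zeq} and \eqref{veq} become
\begin{equation}\label{sys}
\begin{cases}
\partial_tN-N''+2r^{-2}N=3q^2N+2qM,\\
\partial_tM-M''+VM+\sqrt2\,ahQ=\mathcal EN,\\
\Ry\partial_tQ-Q''+6r^{-2}Q-\sqrt2\,ahM=0,
\end{cases}
\end{equation}
where
$$V=\f2{r^2}+5q^2-2\ell',\qquad
\mathcal EN=2q'(\partial_r-\ell)N-2q(\partial_r-\ell)^2N-8q^3N .$$
The amplitude $a$ enters only through the skew-symmetric coupling of $M$ and $Q$.

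\subsection{The eigenvalue problem}
We look for solutions of \eqref{sys} of the form
$$\big(t^{\kappa+\f12}N(y),\ t^\kappa M(y),\ t^\kappa Q(y)\big),\qquad\kappa\in\C .$$
The profiles may be complex, since \eqref{sys} has real coefficients and we shall take real parts at the end. From now on the coefficients are evaluated at $t=1$. The problem is
\begin{equation}\label{N}
\mathcal A_\kappa N:=-N''-\f y2N'+\Big(\kappa+\f12+\f2{y^2}\Big)N=3q^2N+2qM,
\end{equation}
together with the following system for $g=\mathcal EN$:
\begin{equation}\label{MQ}
\begin{cases}
-M''-\f y2M'+(\kappa+V)M+\sqrt2\,ahQ=g,\\
-Q''+\Ry\big(\kappa Q-\f y2Q'\big)+6y^{-2}Q-\sqrt2\,ahM=0 .
\end{cases}
\end{equation}

Let $H=H^1_0(0,\infty)$, with dual $H'$. Let $H_\Ry=H$ if $\Ry>0$, and $H_0=\{Q:\ Q',\,Q/y\in L^2\}$. Lemma \ref{l2} has three consequences. First, $V=6y^{-2}+5q^2-2p'$ satisfies
\begin{equation}\label{V}
-2\le V\le C_\omega(1+y^{-2}).
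\end{equation}
Second, $\mathcal E:H\to H'$ is bounded. Indeed, $\partial_y-\ell$ maps $H$ to $L^2$ by Hardy's inequality, and $q,q',q\ell$ are bounded. Third, multiplication by $q$ is compact from $H$ to $L^2$, since $q\to0$ at infinity.

\begin{Lemma}\label{l3}
Let $\Re\kappa>3$ and $g\in H'$.
\begin{enumerate}
\item The equation $\mathcal A_\kappa N=g$ has a unique solution $N=\mathcal A_\kappa^{-1}g\in H$. If $g\in L^2$, then $\|N\|_H\le(\Re\kappa)^{-1/2}\|g\|_{L^2}$.
\item System \eqref{MQ} has a unique solution $(M,Q)\in H\times H_\Ry$. Writing $M=\mathcal S_{a,\kappa}g$, we have $\|\mathcal S_{a,\kappa}\|_{H'\to H}\le1$.
\item Both solution operators are holomorphic in $\kappa$, and $\|q\mathcal S_{a,\kappa}\|_{H'\to L^2}\to0$ as $a\to\infty$, locally uniformly in $\kappa$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $(M,Q)\in H\times H_\Ry$ solve \eqref{MQ}, and let $\xi$ be a cutoff function equal to $1$ near $0$. Test the equations with $\xi(y/n)\bar M$ and $\xi(y/n)\bar Q$, add, and take real parts. The terms containing $a$ cancel. Letting $n\to\infty$, we obtain
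\begin{equation}\label{id}
\begin{split}
\int_0^\infty\Big(&|M'|^2+\big(\Re\kappa+\tfrac14+V\big)|M|^2\\
&+|Q'|^2+\f6{y^2}|Q|^2+\Ry\big(\Re\kappa+\tfrac14\big)|Q|^2\Big)dy=\Re\langle g,M\rangle .
\end{split}
\end{equation}
In view of \eqref{V}, this gives uniqueness, the bound in (2), and a bound for $Q$ in $H_\Ry$ independent of $a$. The Dirichlet problem on $(0,n)$ is solvable by the Lax--Milgram lemma with the same bounds, and a weak limit as $n\to\infty$ gives existence. Part (1) is proved in the same way. Holomorphy follows from the resolvent identity.

For the last assertion, let $a_n\to\infty$, let $\kappa_n$ be bounded, and let $\|g_n\|_{H'}\le1$. The solutions $(M_n,Q_n)$ are bounded in $H\times H_\Ry$. Dividing the second equation of \eqref{MQ} by $a_n$, we see that $hM_n\to0$ in distributions. As $h>0$, it follows that $M_n\to0$ weakly in $H$. By compactness, $qM_n\to0$ in $L^2$.
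\end{proof}

Thus the term $2qM$ disappears from \eqref{N} as $a\to\infty$. The equation that remains is unstable.

\begin{Lemma}\label{l4}
There are a real number $\kappa_0=\kappa_0(\omega)$ and a nonzero $N_0\in H$ such that $\mathcal A_{\kappa_0}N_0=3q^2N_0$, and $\kappa_0(\omega)\to+\infty$ as $\omega\to\infty$.
\end{Lemma}

\begin{proof}
The operator $-\partial_y^2-\f y2\partial_y$ is symmetric for the weight $e^{y^2/4}$, and $H^1_0$ with this weight embeds compactly in $L^2$ with this weight. Hence the supremum
$$\kappa_0+\f12=\sup_{N\ne0}\f{\int_0^\infty\big(3q^2N^2-N'^2-2y^{-2}N^2\big)e^{y^2/4}dy}{\int_0^\infty N^2e^{y^2/4}dy}$$
is attained at some $N_0\in H$, which solves the equation. Insert a fixed test function equal to $1$ on $[1,2]$. By \eqref{pq} we get $\kappa_0\ge\omega/C-C$, with $C$ independent of $\omega$.
\end{proof}

Choose $\omega_k$ so that $\kappa_0\ge2k+5$ for all $\omega\ge\omega_k$.

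\begin{Lemma}\label{l5}
Let $\omega\ge\omega_k$. For $a\ge a_0(\omega,\Ry)$ there is $\kappa$ with $|\kappa-\kappa_0|\le1$ for which \eqref{N}--\eqref{MQ} has a solution in $H\times H\times H_\Ry$ with $N\ne0$.
\end{Lemma}

\begin{proof}
Consider on $H$ the operators
$$K_\infty(\kappa)=I-3\mathcal A_\kappa^{-1}q^2,\qquad
K_a(\kappa)=K_\infty(\kappa)-2\mathcal A_\kappa^{-1}q\,\mathcal S_{a,\kappa}\mathcal E .$$
They are compact perturbations of the identity and are holomorphic in $\Re\kappa>3$. By Lemma \ref{l3}, $K_a\to K_\infty$ in norm, locally uniformly, and $K_\infty(\kappa)$ is invertible for large $\Re\kappa$. By the analytic Fredholm theorem, there is a closed disc $U$ centered at $\kappa_0$, of radius at most $1$, such that $K_\infty$ is invertible on $\partial U$. Hence $\|K_a(\kappa)^{-1}\|\le C$ on $\partial U$ for all large $a$.

If $K_a$ were invertible throughout $U$, the maximum principle would give
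$$\|N_0\|_H\le C\|K_a(\kappa_0)N_0\|_H.$$
This is false for large $a$, because $K_\infty(\kappa_0)N_0=0$. So $K_a(\kappa)$ has a nontrivial kernel for some $\kappa\in U$, which is the assertion.
\end{proof}

\subsection{Proof of Proposition \ref{P1}}
Let $\kappa,N,M,Q$ be given by Lemma \ref{l5}. The profiles are smooth for $y>0$. In accordance with \eqref{NMQ}, define
$$\beta=\f Nb,\qquad \alpha'=\f{M+2qN}b,\qquad v(y)=-\sqrt2\,a\int_y^\infty\f{Q(y')}{y'^2}\,dy',$$
and attach the factor $t^{\kappa+1/2}$ to $\alpha,\beta$ and the factor $t^{\kappa-1/2}$ to $v$. Reversing the computation in Section 4.1, we obtain \eqref{veq}, the second equation of \eqref{ab}, and the $r$-derivative of the first. The error in the first equation is thus a constant times $t^{\kappa-1/2}$. Since $\kappa+\f12\neq0$, it is removed by the choice of the additive constant in $\alpha$.

Multiply the solution by a constant so that $N$ is real and nonzero at some point, and take the real parts of $v,\alpha,\beta$. Then \eqref{ans} defines a pair $(\u_*,\eta_*)$, and $\eta_*$ does not vanish identically on any $(0,T]$.

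We next check integrability. From $Q',Q/y\in L^2$ and Hardy's inequality we get $v,\,yv',\,y^2v''\in L^2(0,\infty)$. Hence $\u_*(t)\in\dot H^1(\R^3)\subset L^6$. If $\Ry>0$, then also $Q\in L^2$, so $yv,\,y^2v'\in L^2$ and $\u_*(t)\in H^1(\R^3)$. The function $b$ is comparable to $\min(y^2,1)$, and $b\alpha',b\beta'\in L^2$. Hardy's inequality on $(0,1)$ and on $(1,\infty)$ gives $b\alpha/y,\,b\beta/y\in L^2$. Since $|\Psi''|\le C|\Psi'|/r$, it follows that $\eta_*(t)\in\dot H^1(\R^3)$. By scaling, all these norms tend to zero as $t\to0$, and $\u_*\in Y_{\Re\kappa}$.

The equations extend across the origin. For the heat equation this holds because a point has zero capacity. The momentum equation is known for the test fields $\curl A$ with $A$ supported away from $0$. Any divergence-free test field can be written as $\curl A$ with $A\in C_c^\infty(\R^3)$ and $A(0)=0$. Cutting $A$ off in $B_\delta$ changes $\curl A$ by $O(\delta^{1/2})$ in $H^1$, so the equation holds for this field too.

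Thus $(\u_*,\eta_*)$ solves \eqref{lin} with zero initial data. By uniqueness for the heat and Stokes equations,
$$\eta_*=-\cH_{\R^3}(\F\u_*),\qquad \u_*=\cV_{\R^3}\Sigma(\F,\nabla\eta_*).$$
Lemma \ref{l1} gives $\eta_*\in X_{\Re\kappa}\subset X_{2k+3}$. The proof of Proposition \ref{P1} is complete.

\bigskip
\section{Construction of Solutions}

In this section $\omega\ge\omega_k$, $\Ry$ and $a\ge a_0$ are fixed. We first invert $I-\cL$, then construct an approximate solution, and finally apply the contraction principle.

\subsection{A right inverse for the linearized problem}
Let $\theta=e^{-2\pi/\omega}$, so that $\Psi(\theta x,\theta^2t)=\Psi(x,t)$. We always take $T$ among the numbers $t_n=\theta^{2n}$, $n\ge0$.

\begin{Lemma}\label{l6}
For all $\sigma>1/8$ outside a countable set, $I-\cL$ has a bounded right inverse $\mathcal R$ on $X_\sigma$, whose norm is independent of $T$.
\end{Lemma}

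\begin{proof}
By scaling we may take $T=1$. Consider in $\R^3$ the system
\begin{equation}\label{Gu}
\begin{cases}
\Ry\partial_t\u-\D\u+\nabla P=-\Dv\Sigma(\F,\G),\qquad\Dv\u=0,\\
\partial_t\G-\D\G=\nabla(g-\F\u).
\end{cases}
\end{equation}
Its state is $Z=(\G,\u)\in L^4$ if $\Ry>0$, and $Z=\G\in L^4$ if $\Ry=0$. By the kernel bounds in Lemma \ref{l1} and Gronwall's inequality, it is well posed on compact subintervals of $(0,\infty)$. Let $\mathcal MZ$ be the state at time $1$ of the solution with $g=0$ whose state at time $\theta^2$ is $\theta^{-1}Z(\cdot/\theta)$.

If $\F$ is replaced by $0$, this operator has norm at most $\theta^{-1/4}$. The remaining Duhamel terms are compact. Indeed, multiplication by $\F(t)\in L^4$ followed by a derivative of the heat semigroup is compact, as one sees by approximating $\F(t)$ with test functions, and the norms of these operators are integrable in time. Hence the spectrum of $\mathcal M$ outside the closed disc of radius $\theta^{-1/4}$ consists of isolated eigenvalues. So for all $\sigma>1/8$ outside a countable set, $\mathcal M_\sigma=\theta^{2\sigma}\mathcal M$ has no spectrum on the unit circle. Let $P_-$ and $P_+$ be its spectral projections for the inside and the outside of that circle.

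Given $\xi\in X_\sigma$, put $g=-\F\,\cV_{\R^3}\Sigma(\F,\nabla\xi)$. In terms of $Z_n=\theta^{(1-2\sigma)n}Z(\theta^n\cdot,t_n)$, solving \eqref{Gu} on $[t_{n+1},t_n]$ amounts to
$$Z_n=\mathcal M_\sigma Z_{n+1}+J_n,\qquad n\ge0 .$$
Here $J_n$ depends linearly on $\xi$, and $\|J_n\|_{L^4}\le C\|\xi\|_{X_\sigma}$ by scaling. This recursion has the bounded solution
$$Z_n=\sum_{j\ge n}\mathcal M_\sigma^{\,j-n}P_-J_j-\sum_{0\le j<n}\mathcal M_\sigma^{\,j-n}P_+J_j,$$
where negative powers are taken on the range of $P_+$. We obtain a solution of \eqref{Gu} on $(0,1]$ with $\|Z(t)\|_{L^4}\le Ct^{\sigma-1/8}\|\xi\|_{X_\sigma}$. This tends to zero as $t\to0$, so
$$\u=\cV_{\R^3}\Sigma(\F,\G),\qquad \G=\nabla\cH_{\R^3}(g-\F\u).$$
Then $\mathcal R\xi=\xi+\cH_{\R^3}(g-\F\u)$ satisfies $(I-\cL)\mathcal R\xi=\xi$, and Lemma \ref{l1} gives the required bound.
\end{proof}

We fix such a $\sigma$ as follows:
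\begin{equation}\label{sig}
\sigma\in(2k+1,2k+2)\ \text{ if }\u_0=0\text{ and }\d_1\equiv\e_3,\qquad \sigma\in(\tfrac18,\tfrac14)\ \text{ otherwise}.
\end{equation}
Below, $o(1)$ denotes a quantity that tends to zero with $T$, all data being fixed. We write $\delta$ for any quantity which is $o(1)$ in cases (A) and (B), and which is at most $Cc+o(1)$ in case (C), with $C$ depending only on $k,\omega,\Ry,\O$.

\subsection{The approximate solution}
Write $(\d_0-\e_3)/c=\psi_1+\hat\psi_0$, where
$$\psi_1=(\d_1-\e_3)/c,\qquad \hat\psi_0=\big(a\chi|x|^{i\omega},\ \zeta/c\big).$$
For small $T$ there is a bounded radial solution in $\R^3$ of
$$\hat\psi=e^{t\D}\hat\psi_0+\cH_{\R^3}\cF(\hat\psi).$$
In cases (A) and (B) this is standard. In case (C) we have $|\hat\psi_0|\le2a$ and $\nabla(\hat\psi_0-a|x|^{i\omega})\in L^4(\R^3)$, so $\|e^{t\D}\hat\psi_0\|_{X_0}\le C+o(1)$. For small $c$, Lemma \ref{l1} and the contraction principle give a solution with $\|\hat\psi-e^{t\D}\hat\psi_0\|_{X_0}\le Cc$.

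In all cases $|\nabla^2\hat\psi|\le C/t$ by parabolic regularity, and
$$(\partial_t-\D)|\hat\psi|^2=-2|\nabla\hat\psi|^2+2\hat\psi\cdot\cF(\hat\psi)\le C|\hat\psi|^2,$$
where in case (C) we used $c|\hat\psi||\e_3+c\hat\psi|\le1$. Hence $|\hat\psi|^2\le Ce^{t\D}|\hat\psi_0|^2$. By interpolation, $\hat\psi$ and $\nabla\hat\psi$ are $O(t^j)$ outside $B_{2r_0}$, for every $j$. It also follows that $\|\cF(\hat\psi)\|_{L^2}$ is bounded in cases (A) and (B). In case (C) it is $O(t^{-1/4})$. Therefore
\begin{equation}\label{init}
\|\hat\psi(t)-\hat\psi_0\|_{H^1}\to0\ \text{ as }t\to0,\qquad \|\hat\psi(t)-\hat\psi_0\|_{L^2}\le Ct^{1/2}.
\end{equation}

Let $\chi_1\in C_c^\infty(B_{3r_0})$ be radial and equal to $1$ on $B_{2r_0}$, and set
$$\psi^0=\chi_1\hat\psi+\psi_1,\qquad g^0=\D\psi^0+\cF(\psi^0)-\partial_t\psi^0 .$$
The two parts of $\psi^0$ have disjoint supports. The error $g^0$ is bounded, and it is $O(t^j)$ for every $j$ when $\psi_1=0$. With $\F_1=\F{\bf 1}_{B_{r_0}}$, the estimates above give
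\begin{equation}\label{close}
\|\nabla\psi^0-\F_1\|_{L^4(\O)}+\|\F-\F_1\|_{L^4(\R^3)}\le\delta\,t^{-1/8}.
\end{equation}

Let $\u^0$ solve the linear Stokes problem in $\O$ with initial value $\u_0$ and force $-\Dv(\nabla\psi^0\odot\nabla\psi^0)$. The radial part of $\psi^0$ contributes only a pressure, and the remaining force is smooth and independent of time. Hence $\u^0$ is bounded in $H^1_0(\O)$, and $\u^0=0$ in the first case of \eqref{sig}. By Lemma \ref{l1} and \eqref{sig}, in both cases,
\begin{equation}\label{src}
\|\u^0\|_{Y_0}+\|\cV_\O(\u^0\otimes\u^0)\|_{Y_\sigma}
+\|\cH_\O(\u^0\cdot\nabla\psi^0)\|_{X_\sigma}+\|\cH_\O g^0\|_{X_\sigma}=o(1).
\end{equation}
For the third term we used $\|\u^0\cdot\nabla\psi^0\|_{L^{12/5}}\le Ct^{-1/8}$.

\subsection{The fixed point}
The pair $(\u,\psi)=(\u^0+\w,\psi^0+\eta)$ solves \eqref{e2} with the required initial and boundary values if
\begin{align}
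\w&=\cV_\O\big(\Sigma(\nabla\psi^0,\nabla\eta)+\nabla\eta\odot\nabla\eta+\Ry\,\u\otimes\u\big),\label{w}\\
\eta&=\cH_\O\big(-\u\cdot\nabla\psi+\cF(\psi)-\cF(\psi^0)+g^0\big).\label{eta}
\end{align}
Let $\mathcal B$ be the closed unit ball of $X_\sigma$. In Lemma \ref{l1}, each term which is quadratic in $(\w,\eta)$ gains a factor $T^\sigma$. Hence, for small $T$ and $\eta\in\mathcal B$, equation \eqref{w} has a unique solution $\w[\eta]$ in a fixed ball of $Y_\sigma$. By \eqref{close} and \eqref{src}, the map
$$\eta\mapsto\w[\eta]-\cV_\O\Sigma(\F_1,\nabla\eta)$$
from $\mathcal B$ to $Y_\sigma$ has supremum and Lipschitz constant at most $\delta$. Let $\mathcal T(\eta)$ denote the right side of \eqref{eta} with $\w=\w[\eta]$.

\begin{Lemma}\label{l7}
The map $\mathcal T-\cL:\mathcal B\to X_\sigma$ has supremum and Lipschitz constant at most $\delta$.
\end{Lemma}

\begin{proof}
Let $\eta,\tilde\eta\in\mathcal B$. The difference $\cF(\psi^0+\eta)-\cF(\psi^0+\tilde\eta)$ is bounded pointwise by $C|\eta-\tilde\eta|$ in cases (A) and (B). In case (C) we have $|\e_3+c\psi^0|\le2$, and the $L^2(\O)$ norm of this difference is at most $Cc\,t^{\sigma-1/4}\|\eta-\tilde\eta\|_{X_\sigma}$. Define
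$$\cL_O\eta=-\cH_O\big(\F_1\cV_O\Sigma(\F_1,\nabla\eta)\big).$$
By Lemma \ref{l1}, \eqref{close} and \eqref{src}, both $\mathcal T-\cL_\O$ and $\cL-\cL_{\R^3}$ satisfy the asserted bounds. It remains to show that $\|\cL_\O-\cL_{\R^3}\|=o(1)$.

Let $\eta\in\mathcal B$ and ${\bf v}=(\cV_\O-\cV_{\R^3})\Sigma(\F_1,\nabla\eta)$. In $B_{4r_0}$ we have $\Dv{\bf v}=0$ and $(\Ry\partial_t-\D)\curl{\bf v}=0$. If $\Ry>0$, these equations remain valid after ${\bf v}$ is extended by zero to $t<0$. Interior regularity, first for $\curl{\bf v}$ and then for ${\bf v}$, gives
$$\|{\bf v}(t)\|_{L^\infty(B_{r_0})}\le Ct^{\sigma-\f12+\f3{2m}}\le Ct^{\sigma-\f14}.$$
Thus $\|\F_1{\bf v}\|_{L^4}\le Ct^{\sigma-3/8}$, and $\|\cH_\O(\F_1{\bf v})\|_{X_\sigma}\le CT^{1/4}$.

Next, $g=\F_1\cV_{\R^3}\Sigma(\F_1,\nabla\eta)$ is supported in $\overline{B_{r_0}}$. By the Gaussian decay of the heat kernel, $\xi=\cH_{\R^3}g$ and its gradient are $O(t^j)$ in $L^4\cap L^\infty$ outside $B_{2r_0}$, for every $j$. Since
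$$\cH_\O g-\xi=(\chi_1-1)\xi+\cH_\O\big(2\nabla\chi_1\cdot\nabla\xi+\xi\D\chi_1\big),$$
this difference is $o(1)$ in $X_\sigma$, uniformly in $\eta\in\mathcal B$. The lemma follows.
\end{proof}

In case (C) choose $\Lambda$ large, and then in all cases choose $T$ small, so that
$$\delta\|\mathcal R\|\le\tfrac12,\qquad \|\eta_*\|_{X_\sigma}\le\tfrac12 .$$
The second inequality can be achieved because $\sigma<2k+3$. For each $\tau\in[-1,1]$, the map
\begin{equation}\label{fp}
\eta\mapsto\tau\eta_*+\mathcal R\big(\mathcal T(\eta)-\cL\eta\big)
\end{equation}
is a contraction of $\mathcal B$. Let $\eta^\tau$ be its fixed point. Applying $I-\cL$ and using $\eta_*=\cL\eta_*$, we get $\eta^\tau=\mathcal T(\eta^\tau)$. In particular $\eta^\tau$ vanishes outside $\O$, and
$$\u^\tau=\u^0+\w[\eta^\tau],\qquad \d^\tau=\e_3+c(\psi^0+\eta^\tau)$$
solve the normalized problem. If $\d^\tau=\d^{\tau'}$, then $\eta^\tau=\eta^{\tau'}$, and \eqref{fp} gives $(\tau-\tau')\eta_*=0$. Hence the directors $\d^\tau$ are pairwise distinct.

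\bigskip
\section{Non-Uniqueness}

We now verify the remaining properties of the solutions, working in the normalized variables.

\subsection{Regularity}
By construction $\d^\tau$ is bounded, and
\begin{equation}\label{crit}
\|\nabla\d^\tau(t)\|_{L^4}\le Cc\,t^{-\f18},\qquad \|\u^\tau(t)\|_{L^m}\le Ct^{\f3{2m}-\f12}.
\end{equation}
The exponents $4$ and $m$ exceed the dimension. The usual bootstrap for the heat and Stokes equations therefore shows that the solution is smooth in $\overline\O\times(0,T]$. The bounds \eqref{crit} are scale invariant, so the same bootstrap on $(t/2,t)$ gives
\begin{equation}\label{high}
\|\partial_t^j\nabla^l\u^\tau(t)\|_{L^m}\le C_{j,l}\,t^{\f3{2m}-\f12-j-\f l2},\qquad j,l\ge0.
\end{equation}

If $\u_0=0$ and $\d_1\equiv\e_3$, then $\u^\tau\in Y_\sigma$ with $\sigma>2k+1$. Interpolating between this bound and \eqref{high} on $\O\times(t/2,t)$, we obtain
$$\|\partial_t^j\nabla^l\u^\tau(t)\|_{L^\infty}\le C\,t^{\f{\sigma-1}2-j-\f l2}.$$
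The exponent is positive for $j+l\le k$. Hence $\u^\tau\in C^k(\overline\O\times[0,T])$.

For general data, \eqref{init} and $\sigma>1/8$ show that $\d^\tau(t)\to\d_0$ in $H^1$ as $t\to0$, and that $\u^\tau(t)\to\u_0$ in $L^2$ if $\Ry>0$. Moreover,
\begin{equation}\label{rate}
\|\d^\tau(t)-\d_0\|_{L^2}\le Ct^{1/8}.
\end{equation}

\subsection{The constraint and the energy equality}
In case (C), the function $\xi=|\d^\tau|^2-1$ vanishes on $\partial\O$ and satisfies
$$\partial_t\xi+\u^\tau\cdot\nabla\xi-\D\xi=2|\nabla\d^\tau|^2\xi .$$
Using $\|\xi\|_{L^4}\le C\|\xi\|_{L^2}^{1/4}\|\nabla\xi\|_{L^2}^{3/4}$ and \eqref{crit}, we get
\begin{equation}\label{gr}
\f d{dt}\|\xi\|_{L^2}^2\le\f{Cc^8}t\|\xi\|_{L^2}^2,
\end{equation}
where $C$ depends only on $k,\omega,\Ry,\O$. Increase $\Lambda$ so that $Cc^8\le1/8$. Since $|\d_0|=1$, \eqref{rate} and \eqref{gr} yield
$$\|\xi(t)\|_{L^2}^2\le C(t/t')^{1/8}(t')^{1/4}\to0\qquad\text{as }t'\to0.$$
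Thus $|\d^\tau|=1$. If $\d_1$ takes values in $S^2_+$, then so does $\d_0$, and the same argument for $\xi=\min(d^\tau_3,0)$ shows that $d_3^\tau\ge0$.

In all three cases the solution is classical for $t>0$, so it satisfies the energy equality between any two positive times. The strong convergence to the initial data allows us to let the first time tend to zero. Hence each $(\u^\tau,\d^\tau)$ is a regular weak solution.

\subsection{The velocities are distinct}
Suppose that $\u^\tau=\u^{\tau'}$, and let $\xi=\d^\tau-\d^{\tau'}$. The transport term drops out of the $L^2$ estimate for $\xi$. In cases (A) and (B) the directors are bounded and $f$ is locally Lipschitz, so $\xi=0$ by Gronwall's inequality. In case (C),
$$|f(\d^\tau)-f(\d^{\tau'})|\le\big(|\nabla\d^\tau|+|\nabla\d^{\tau'}|\big)|\nabla\xi|+|\nabla\d^\tau|^2|\xi| .$$
This leads again to \eqref{gr}, and $\xi=0$ as before. Since the directors are pairwise distinct, $\tau=\tau'$.

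The proofs of Theorems \ref{T1} and \ref{T2} are complete.

\subsection{Proof of Corollary \ref{C1}}
Divergence-free fields in $H^1_0$ are dense in $L^2_{\rm div}$. A point has zero capacity, so smooth maps $\d_1$ which equal $\e_3$ near the origin are dense in $H^1(\O;\R^3)$. The same holds in $H^1(\O;S^2_+)$, because stereographic projection identifies $S^2_+$ with a closed disc, which is convex.

Fix such a $\d_1$, and fix $\omega$ and $s$ as in the relevant theorem. In \eqref{data} take $\chi=\chi_0(x/r_0)$ with a fixed cutoff $\chi_0$. Take $\zeta=0$ in cases (A) and (B), and $\zeta$ as in Theorem \ref{T2} in case (C). Then $\d_0-\d_1$ is bounded and supported in $B_{r_0}$, and $|\nabla(\d_0-\d_1)|\le C/|x|$ with $C$ independent of $r_0$. Therefore
$$\|\d_0-\d_1\|_{H^1}^2\le Cr_0\to0\qquad\text{as }r_0\to0 .$$
The proof of Corollary \ref{C1} is complete.

\bigskip

\end{document}
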